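# The density of states at a disordered Weyl point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Weyl operator with a smooth Gaussian random potential of strength $g$. We prove that the density of states at the nodal energy is positive for every $g>0$, and that it equals $\exp(-(S+o(1))/g^2)$ as $g\to0$. Here $S$ is the least Gaussian action of a potential that binds a zero mode. The cubic law of the clean system survives down to energies $\exp(-(S+o(1))/2g^2)$ and no further.

## 1. Introduction

Let $H_0=\boldsymbol\sigma\cdot(-i\nabla)$ be the Weyl operator on $L^2(\mathbb R^3,\mathbb C^2)$. Its density of states, $E^2/2\pi^2$, vanishes at the nodal energy $E=0$. This is the defining property of a semimetal. We ask whether it survives in
$$H=H_0+gV,$$
where $V$ is a Gaussian random potential and $g$ is small.

The answer has been disputed. Weak disorder is irrelevant in perturbation theory. This suggests that the density of states $\rho_g(0)$ vanishes below a critical strength $g_c>0$ [Fr, SR]. Nandkishore, Huse and Sondhi [NHS] argued that rare regions, in which $gV$ binds a zero mode, give instead $\rho_g(0)\approx e^{-S/g^2}$, with $S$ an instanton action. Buchhold, Diehl and Altland [BDA] then studied the fluctuations around the instanton and concluded that $\rho_g(0)=0$. Simulations favour the rare regions [PHD, WHDP]; see the review [PW].

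Few rigorous results bear on the question. Positivity of the density of states is known for lattice Anderson models [We, HM] and for continuum Schrödinger operators [DGHKM]. Ziegler and Sinner [ZS] adapted this type of argument to regularized Weyl fermions. These bounds do not identify the exponent, and they do not show that $\rho_g(0)$ is small. Antinucci, Fresta and Porta [AFP] controlled weak disorder in a hierarchical version of the model. We are not aware of an exponentially small upper bound for a non-hierarchical model.

Our main result, Theorem 2.1, shows that $\rho_g(0)>0$ for all $g>0$ and that
$$\lim_{g\to0}g^2\log\rho_g(0)=-S .$$
This confirms the prediction of [NHS], with the exact exponent.

Our use of comparison operators loosely follows an idea of Cárdenas, Pavez and Stockmeyer [CPS], who built on [Gr]. To estimate spectral projections of a Dirac operator, which is not semibounded, they add a mass term on the region where states can live. The resulting *comparison operator* has a gap, and its resolvent controls the projections whatever the spectral type. Three obstacles arise in the case of the density of states.

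1. *The Weyl operator has no mass matrix and admits no Dirichlet–Neumann bracketing.* We use $H-i\delta u$, with $u\ge0$ localized. After doubling, this is a Dirac operator with position-dependent mass $\delta u$. Its gap turns one compactly supported quasimode into a lower bound on the density of states, regardless of the potential elsewhere.

2. *The allowed regions are random.* They are the places where the local action of $gV$ is close to $S$ or larger. We switch the potential off there and add a mass $1/L$. The resolvent of this operator must be controlled for exponentially large $L$, although it still contains non-perturbative fluctuations. We do this with a corrector and Gaussian concentration, as in homogenization theory [AL, GO].

3. *Exponentially many rare regions could act coherently.* We control their long-wavelength response by averaging over a single Gaussian variable that shifts all of them at once.

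*Organization of the paper.* Section 2 contains the model and the results, and Section 3 some standard facts. The lower bounds on $\rho_g$ are proved in Section 4. Section 5 analyses the rare regions, and Section 6 the comparison operator. The upper bounds are proved in Section 7. An appendix treats zero modes.

## 2. The model and main results

### 2.1. The model

Write $D=-i\nabla$ and $H_0=\boldsymbol\sigma\cdot D$. We denote by $B_r(x)$ the ball of radius $r$ about $x$, and put $B_r=B_r(0)$.

**Condition 1.** $V=w*\xi$, where $\xi$ is real white noise on $\mathbb R^3$ and $w\in C_c^\infty(B_1)$ is even and nonnegative, with $\int w=1$.

For smooth real $W$, the operator $H_0+W$ is essentially self-adjoint on $C_c^\infty$ [Th, Theorem 4.3]. Its domain lies in $H^1_{\rm loc}$ and contains the compactly supported elements of $H^1$. In particular $H=H_0+gV$ is well defined almost surely.

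Let $P_I(H)$ be its spectral projections. The density of states measure is $N(I)=\mathbb E\|1_{[0,1]^3}P_I(H)\|_{\rm HS}^2$. By stationarity,
$$\mathbb E\|u^{1/2}P_I(H)\|_{\rm HS}^2=N(I)\int u\qquad\text{for bounded }u\ge0. \tag{2.1}$$
The instanton action is
$$S=\inf\big\{\tfrac12\|h\|_2^2:\ h\in L^2(\mathbb R^3,\mathbb R),\ \ker(H_0+w*h)\ne\{0\}\big\}.$$
By Lemma A.1, $0<S<\infty$.

### 2.2. Main result

**Theorem 2.1.** *Assume Condition 1. For every $g>0$, the measure $N$ has a density $\rho_g$ which is locally bounded and locally bounded away from zero. Moreover, for every $\varepsilon\in(0,S)$ there are $g_0,r_0,C>0$ such that the following hold for $0<g\le g_0$.*

*(i) $\rho_g(E)\ge e^{-(S+\varepsilon)/g^2}$ for a.e. $|E|\le r_0$.*

*(ii) $\rho_g(E)\le e^{-(S-\varepsilon)/g^2}$ for a.e. $|E|\le e^{-2S/(3g^2)}$.*

*(iii) $N([-r,r])\le Cr^3+re^{-(S-\varepsilon)/g^2}$ for $0<r\le r_0$.*

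*(iv) $N([-r,r])\ge r^3/C$ for $e^{-(S-\varepsilon)/(2g^2)}\le r\le r_0$.*

**Remark 2.2.** We do not determine the prefactor of $e^{-S/g^2}$. The theorem says nothing about spectral type or transport.

### 2.3. Consequences of the main result

Let $\rho_g^+(0)$ and $\rho_g^-(0)$ be the upper and lower limits of $N([-r,r])/2r$ as $r\downarrow0$. Both corollaries follow by letting $\varepsilon\downarrow0$.

**Corollary 1.** *$\rho^-_g(0)>0$ for every $g>0$, and $g^2\log\rho_g^\pm(0)\to-S$ as $g\to0$.*

**Corollary 2.** *For $\beta>0$ and $r=e^{-\beta/g^2}$,*
$$\lim_{g\to0}g^2\log N([-r,r])=-\min\{3\beta,\ \beta+S\}.$$

Thus the semimetal law gives way to a constant density of states at the energy $e^{-S/2g^2}$.

## 3. Preliminaries

### 3.1. Gaussian measures

We use two classical facts about white noise, on $\mathbb R^3$ or on a torus [Bo, Chapters 2 and 4]. The Cameron–Martin formula states that, for $F\ge0$ and real $k\in L^2$,
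$$\mathbb EF(\xi)=\mathbb E\big[F(\xi+k)\,e^{-\xi(k)-\|k\|_2^2/2}\big]. \tag{3.1}$$
Borell's inequality implies that, if $\mathbb P(\mathcal A)\ge\frac14$ and $r\ge1$, then
$$\mathbb P(\mathcal A')\ge1-e^{-(r-1)^2/2}\quad\text{for every event }\mathcal A'\supset\mathcal A+\{k:\|k\|_2\le r\}. \tag{3.2}$$
In particular $\mathbb P(\sup_{B_1}|V|>t)\le Ce^{-ct^2}$.

### 3.2. Elliptic estimates

On $\mathbb R^3$, the kernel of $H_0^{-1}$ is bounded by $C|x-y|^{-2}$. By the Hardy–Littlewood–Sobolev inequality, $H_0^{-1}$ maps $L^{3/2}$ to $L^3$ and $L^{6/5}$ to $L^2$. The Calderón–Zygmund and Morrey inequalities give
$$\|\nabla\phi\|_{L^6(B_\varrho)}\le C\big(\|H_0\phi\|_{L^6(B_{2\varrho})}+\varrho^{-1}\|\phi\|_{L^6(B_{2\varrho})}\big), \tag{3.3}$$
$$\|\phi\|_{L^\infty(B_1)}\le C\big(\|H_0\phi\|_{L^6(B_2)}+\|\phi\|_{L^6(B_2)}\big). \tag{3.4}$$
On a ball, cube or torus of size $\varrho$, with $\bar\phi$ the mean of $\phi$,
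$$\|\phi-\bar\phi\|_6\le C\|\nabla\phi\|_2,\qquad\|\phi\|_6\le C(\|\nabla\phi\|_2+\varrho^{-1}\|\phi\|_2). \tag{3.5}$$
Finally, the Kato–Seiler–Simon inequality gives the Schatten bound $\|(H_0-i)^{-1}b\|_{\mathfrak S_4}\le C\|b\|_4$ on $\mathbb R^3$.

## 4. A localized mass term and the lower bounds

### 4.1. Averaging over a coupling constant

In this subsection $H=H_0+W$ is deterministic, $u\ge0$ is bounded, both $W$ and $u$ are smooth, and $H_s=H+su$. We compare $H$ with $H-i\delta u$. In terms of a second set $\tau_j$ of Pauli matrices,
$$\begin{pmatrix}0&H-E+i\delta u\\H-E-i\delta u&0\end{pmatrix}=\tau_1(H-E)-\delta u\,\tau_2 ,$$
so $\delta u$ is a mass term. Part (i) below is the usual spectral averaging bound [CH]. Part (ii) is a converse.

**Lemma 4.1.** *(i) For every Hilbert–Schmidt operator $K$ and Borel set $I$,*
$$\int_{\mathbb R}\|Ku^{1/2}P_I(H_s)\|_{\rm HS}^2\,ds\le\|K\|_{\rm HS}^2|I| .$$
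*(ii) Let $\delta>0$. Let $J$ be the set of energies $E$ for which there is a compactly supported $\phi\in H^1$, with $u>0$ on its support, such that*
$$\|u^{-1/2}(H-E)\phi\|<\tfrac\delta4\|u^{1/2}\phi\|. \tag{4.1}$$
*Then $\int_{-\delta}^\delta\|u^{1/2}P_I(H_s)\|_{\rm HS}^2\,ds\ge|I|/2$ for every Borel set $I\subset J$.*

*Proof.* Fix $\operatorname{Im}z>0$. The function $\Gamma(\zeta)=u^{1/2}(H+\zeta u-z)^{-1}u^{1/2}$ is bounded and holomorphic for $\operatorname{Im}\zeta\le0$. Let $\psi=(H-i\delta u-z)^{-1}u^{1/2}v$. The imaginary part of $\langle\psi,u^{1/2}v\rangle$ gives $\delta\|u^{1/2}\psi\|^2\le\|u^{1/2}\psi\|\|v\|$. This is the gap estimate
$$\|\Gamma(-i\delta)\|\le1/\delta .$$
Put $\nu(ds)=\pi^{-1}\operatorname{Im}\langle v,\Gamma(s)v\rangle\,ds$, a positive measure. Poisson's formula gives
$$\int\frac{\delta^2}{s^2+\delta^2}\,\nu(ds)=\delta\operatorname{Im}\langle v,\Gamma(-i\delta)v\rangle\le\|v\|^2. \tag{4.2}$$
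Letting $\delta\to\infty$, we get $\nu(\mathbb R)\le\|v\|^2$.

As a function of $z$, $\nu([-\delta,\delta])$ is the Poisson integral of the finite measure
$$m_\delta(I)=\int_{-\delta}^\delta\|P_I(H_s)u^{1/2}v\|^2ds .$$
Hence $m_\delta(I)\le\|v\|^2|I|$ for all $\delta$. Summing over $v=K^*e_n$, with $(e_n)$ an orthonormal basis, proves (i).

For (ii), let $E\in J$, $v=u^{1/2}\phi$ and $f=u^{-1/2}(H-z)\phi$. For $z$ near $E$ we have $\|f\|\le\delta\|v\|/4$. The identity $(H-i\delta u-z)\phi=u^{1/2}(f-i\delta v)$ yields
$$\delta\,\Gamma(-i\delta)v=i\big(v-\Gamma(-i\delta)f\big).$$
So the integral in (4.2) is at least $\frac34\|v\|^2$. Its integrand is at most $\frac12+\frac121_{[-\delta,\delta]}$, and therefore $\nu([-\delta,\delta])\ge\frac12\|v\|^2$.

It follows that $m_\delta(I)\ge\frac12\|v\|^2|I|$ for all $I$ in a neighbourhood of $E$. Now use $\|P_Iu^{1/2}v\|\le\|u^{1/2}P_I\|_{\rm HS}\|v\|$ and cover $J$ by countably many such neighbourhoods. ∎

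**Lemma 4.2.** *Suppose that $u=1$ on $B_{2\varrho}(y)$, where $\varrho\ge1$. For $I\subset[-E,E]$,*
$$\int_{\mathbb R}\frac{\|1_{B_\varrho(y)}P_I(H_s)\|_{\rm HS}^2}{(1+|s|)^4}\,ds\le C\varrho^3\Big(1+E+\sup_{B_{2\varrho}(y)}|W|\Big)^4|I| .$$

*Proof.* Take cutoffs $\chi_1,\chi_2\in C_c^\infty(B_{2\varrho}(y))$ with bounded gradients, such that $\chi_1=1$ on $B_\varrho(y)$ and $\chi_2=1$ on $\operatorname{supp}\chi_1$. Put $P=P_I(H_s)$, $A=(H_0-i)^{-1}$ and $\Theta=(H_s-s-i)P$. Then
$$\chi_jP=A(b_j^0P\Theta+b_j^1P),\qquad b^0_j=\chi_j,\quad b^1_j=-W\chi_j-i\boldsymbol\sigma\cdot\nabla\chi_j .$$
Since $b_1^m=b_1^m\chi_2$, we may insert the second identity into the first:
$$\chi_1P=\sum_{m,n\in\{0,1\}}Ab_1^mAb_2^n\,u^{1/2}P\,\Theta^{2-m-n}.$$
Here $\|\Theta\|\le1+E+|s|$. The operators $Ab_1^mAb_2^n$ do not depend on $s$, and their Hilbert–Schmidt norms are at most $C\|b_1^m\|_4\|b_2^n\|_4$. Apply Lemma 4.1(i). ∎

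Split off the component of $\xi$ along $1_{B_3}$. This gives $gV=W+su$, where $u=w*1_{B_3}$ and $s$ is Gaussian and independent of $W$. Lemma 4.2 and (2.1) now show that $N$ has a locally bounded density.

### 4.2. Proof of the lower bounds on $\rho_g$

Let $h,f\in L^2$ be real, with $f\ge0$ compactly supported. Put $u=w*f$ and $b=\|h\|_2+\delta\|f\|_2$. Suppose that, on an event of probability at least $\frac34$, condition (4.1) can be met for $H_0+w*h+gV$ at every $E\in[-E_0,E_0]$. We claim that
$$\rho_g(E)\ge\frac{1}{8\delta\int u}\exp\Big(-\frac{b^2}{2g^2}-\frac{2b}g\Big)\qquad\text{for a.e. }|E|\le E_0. \tag{4.3}$$

By Chebyshev's inequality, $|\xi(h)|+\delta|\xi(f)|\le2b$ with probability at least $\frac34$. Apply (3.1) to $F=\|u^{1/2}P_I(H)\|_{\rm HS}^2$ with $k=(h+sf)/g$. Restrict the expectation to the intersection of the two events, and average over $s\in[-\delta,\delta]$. Lemma 4.1(ii) and (2.1) give (4.3).

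*Positivity for all $g$.* Take $h=0$, $f=1_{B_2}$ and a normalized $\phi\in C_c^\infty(B_1)$. Choose $M$ with $\mathbb P(\sup_{B_1}|V|\le M)\ge\frac34$. For any $E_0$, (4.3) applies with $\delta=5(\|H_0\phi\|+gM+E_0)$.

*Proof of (i).* Choose $h$ with $\frac12\|h\|_2^2<S+\varepsilon/2$ and a normalized $\psi\in\ker(H_0+w*h)$. Fix $\varrho_0\ge1$ with $\|1_{B_{\varrho_0}}\psi\|\ge\frac12$. For $\varrho\ge\varrho_0$ put
$$\phi=\chi(\cdot/\varrho)\psi,\qquad f=1_{B_{\varrho_0+1}}+\varrho^{-3/2}1_{B_{3\varrho}},$$
where $\chi\in C_c^\infty(B_2,[0,1])$ equals $1$ on $B_1$. Then $\|f\|_2$ is bounded uniformly in $\varrho$. Also $\|u^{1/2}\phi\|\ge\frac12$, and $u\ge\varrho^{-3/2}$ on $B_{2\varrho}$.

If $|E|\le1/\varrho$ and $g\sup_{B_{2\varrho}}|V|\le1/\varrho$, then
$$\|u^{-1/2}(H_0+w*h+gV-E)\phi\|\le C_1\varrho^{3/4}\varrho^{-1}.$$
So (4.1) holds with $\delta=9C_1\varrho^{-1/4}$. Fix $\varrho$ so large that $b^2/2<S+\varepsilon/2$. The condition on $V$ has probability at least $\frac34$ for small $g$, and (4.3) proves (i). ∎

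## 5. Analysis of the rare regions

Fix $\varepsilon\in(0,S)$, put $a=\sqrt{2S-\varepsilon}$, and choose $a<a_1<a_2<\sqrt{2S}$. Let $\ell$ be a large integer, $R=\ell^3$, $L\ge20R$ and $\mathbb T=\mathbb R^3/L\mathbb Z^3$. Functions on $\mathbb T$ are also regarded as periodic functions on $\mathbb R^3$.

**In Sections 5 and 6 the constants $c,C$ do not depend on $\ell$, $L$ or $g$.**

### 5.1. Removing the rare regions

We measure the local action of a continuous potential by the seminorms
$$\mathcal N_y(W)=\inf_{h\in L^2(\mathbb R^3,\mathbb R)}\Big\{\|h\|_2+R^2\sup_{B_{2R}(y)}|W-w*h|\Big\}.$$
Directly from the definition,
$$\mathcal N_y(W)\le R^2\sup_{B_{2R}(y)}|W|,\qquad\mathcal N_y(w*k)\le\|k\|_{L^2(B_{2R+1}(y))}, \tag{5.1}$$
$$\|W\|_{L^\infty(B_{2R}(y))}+\|W\|_{L^2(B_{2R}(y))}\le C\,\mathcal N_y(W). \tag{5.2}$$
Let $\vartheta:[0,\infty)\to[0,1]$ be Lipschitz, equal to $1$ on $[0,a_1]$ and to $0$ on $[a_2,\infty)$. Define
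$$\mathcal T(W)=\theta W,\qquad\theta(x)=\frac1{|B_R|}\int_{B_R(x)}\vartheta(\mathcal N_y(W))\,dy .$$
The map $\mathcal T$ commutes with translations. Since $w$ is even, it also commutes with $W\mapsto\check W$, where $\check W(x)=-W(-x)$.

**Definition 1.** A continuous real potential $W$ on $\mathbb T$ is *tame* if, on each ball of radius $2\ell$, it has the form $w*h+e$ with $\|h\|_2\le a_2$ and $|e|\le1/\ell$.

Tame potentials satisfy $|W|\le C$.

**Lemma 5.1.** *Let $\ell$ be large and $W$ continuous and real on $\mathbb T$. Then $\lambda\mathcal T(W)$ is tame for $0\le\lambda\le1$. For real $k\in L^2(\mathbb T)$,*
$$\|\mathcal T(W+w*k)-\mathcal T(W)\|_2\le C\|k\|_2 .$$

*Proof.* Let $B$ be a ball of radius $2\ell$ containing a point $x$ with $\theta(x)>0$; on other balls $\mathcal T(W)=0$. Some $y\in B_R(x)$ has $\mathcal N_y(W)<a_2$. So on $B\subset B_{2R}(y)$ we have $W=w*h+e$, with $\|h\|_2<a_2$ and $|e|\le a_2R^{-2}$. Since $|\nabla\theta|\le C/R$,
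$$|\theta W-\theta(x)\,w*h|\le C\ell/R\le1/\ell\qquad\text{on }B .$$
This proves tameness.

Let $W'=W+w*k$, with cutoff $\theta'$. Put $k_y=\|k\|_{L^2(B_{2R+1}(y))}$ and $d_y=|\vartheta(\mathcal N_y(W'))-\vartheta(\mathcal N_y(W))|$. By (5.1), $d_y\le C\min\{1,k_y\}$, and $d_y\neq0$ forces $\mathcal N_y(W)\le a_2+k_y$. So (5.2) gives $d_y\|W\|_{L^2(B_R(y))}\le Ck_y$. By Jensen's inequality,
$$\|(\theta'-\theta)W\|_2^2\le\frac1{|B_R|}\int_{\mathbb T}d_y^2\,\|W\|_{L^2(B_R(y))}^2\,dy\le C\|k\|_2^2 .$$
Finally $\|\theta'\,(w*k)\|_2\le\|k\|_2$. ∎

### 5.2. Local estimates

**Lemma 5.2.** *Let $W$ be tame and $(H_0+W)\psi=F$. For concentric balls $B$ and $2B$ of radii $\ell$ and $2\ell$,*
$$\|\psi\|_{L^6(B)}\le C\big(\|F\|_{L^2(2B)}+\ell^{-1}\|\psi\|_{L^2(2B)}\big), \tag{5.3}$$
$$\|\psi\|_{L^\infty(B)}\le C\big(\ell^{1/2}\|F\|_{L^6(2B)}+\ell^{-1/2}\|\psi\|_{L^6(2B)}\big). \tag{5.4}$$

*Proof.* On $2B$ write $W=U+e$ with $U=w*h$. Let $\chi\in C_c^\infty(2B)$ equal $1$ on $B$, with $|\nabla\chi|\le C/\ell$. On $\mathbb R^3$ we have $(H_0+U)\chi\psi=F_1$, where
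$$|F_1|\le C\,1_{2B}\big(|F|+\ell^{-1}|\psi|\big).$$
Lemma A.2 and Sobolev's inequality give (5.3).

Put $\phi_0=H_0^{-1}F_1$. By Hölder's inequality, $\|\phi_0\|_\infty\le C\ell^{1/2}\|F_1\|_6$. The function $\phi_1=\chi\psi-\phi_0\in H^1$ solves $(H_0+U)\phi_1=-U\phi_0$. Lemma A.2 gives $\|\phi_1\|_6\le C\|U\|_2\|\phi_0\|_\infty$, and (3.4) then gives $\|\phi_1\|_\infty\le C\|\phi_0\|_\infty$. This proves (5.4). ∎

## 6. The comparison operator

### 6.1. The corrector

Put $\eta=1/L$. For tame $W$ define, on $\mathbb T$,
$$G_W=(H_0+W-i\eta)^{-1},\qquad\Psi_W=-i\eta\,G_W\mathbf 1 .$$
Here $G_W$ acts on the columns of the $2\times2$ identity matrix $\mathbf 1$. Thus $\Psi_0=\mathbf 1$, and $\Psi_W\in W^{1,6}\subset L^\infty$ by (3.3). Set
$$[\Phi]=\sup_y\Big(\frac1{|B_\ell|}\int_{B_\ell(y)}|\Phi|^6\Big)^{1/6}.$$
Then $L^{-1/2}\|\Phi\|_6\le[\Phi]\le\ell^{-1/2}\|\Phi\|_6$. Since $(H_0+W)\Psi_W=i\eta(\Psi_W-\mathbf 1)$, estimate (5.4) gives
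$$\|\Psi_W\|_\infty\le C\big(1+[\Psi_W-\mathbf 1]\big). \tag{6.1}$$

**Definition 2.** A tame potential $W$ is *regular* if $[\Psi_W-\mathbf 1]\le\kappa_0$. The constant $\kappa_0\le10^{-2}$ is fixed in the next lemma and does not depend on $\ell$.

**Lemma 6.1.** *If $\kappa_0$ is small and $W$ is regular, then $\|G_WF\|_6\le C\|F\|_2$. Moreover,*
$$G_W=G_0T_1+\Psi_WG_0T_2,\qquad\|T_1\|\le C\ell,\quad\|T_2\|\le C. \tag{6.2}$$

*Proof.* Write $\Psi=\Psi_W$ and $\mu=1/\ell$. Cover $\mathbb T$ by balls $B$ of radius $\ell$ whose doubles have bounded overlap. For $F\in L^2$ put
$$\psi=(H_0+W-i\mu)^{-1}F,\qquad F_1=-i(\mu-\eta)\psi,\qquad\phi=G_0F_1 .$$
Then $\mu\|\psi\|_2\le\|F\|_2$ and $\|\nabla\phi\|_2^2+\eta^2\|\phi\|_2^2=\|F_1\|_2^2\le\|F\|_2^2$. By (5.3),
$$\sum_B\|\psi\|_{L^6(B)}^2\le C\|F\|_2^2. \tag{6.3}$$
The product rule and the equation for $\Psi$ give
$$(H_0+W-i\eta)(\psi+\Psi\phi)=F+TF,\qquad TF=\sum_j\sigma_j(\Psi-\mathbf 1)D_j\phi .$$

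Apply (3.3) to $\phi$ minus its mean on $2B$. Using $H_0\phi=F_1+i\eta\phi$ and (3.5), we obtain
$$\|\nabla\phi\|_{L^6(B)}\le C\ell^{-1}\big(\|\psi\|_{L^6(2B)}+\|\nabla\phi\|_{L^2(2B)}+\eta\|\phi\|_{L^2(2B)}\big).$$
Also $\|\Psi-\mathbf 1\|_{L^3(B)}\le C\ell\kappa_0$. Hölder's inequality and summation over $B$ yield $\|T\|\le C\kappa_0$. Choose $\kappa_0$ so that $\|T\|\le\frac12$.

Then $G_W(1+T)F=\psi+\Psi\phi$, and $\|(1+T)^{-1}\|\le2$. The $L^6$ bound follows from (6.3), (6.1) and (3.5). Formula (6.2) follows because $\|(H_0-i\eta)\psi\|_2\le C\ell\|F\|_2$. ∎

**Lemma 6.2.** *Let $W$ be regular, $W'$ tame, and $d=\|W'-W\|_2\le c\,\ell^{1/2}$. Then*
$$[\Psi_{W'}-\Psi_W]\le Cd\,\ell^{-1/2},\qquad\|\Psi_{W'}-\Psi_W\|_\infty\le C(d+d^{1/3}).$$

*Proof.* The difference $\Delta=\Psi_{W'}-\Psi_W$ equals $-G_W(W'-W)\Psi_{W'}$. By Lemma 6.1 and (6.1),
$$\|\Delta\|_6\le Cd\,\|\Psi_{W'}\|_\infty\le Cd\,\big(1+\ell^{-1/2}\|\Delta\|_6\big).$$
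For small $c$ this gives $\|\Delta\|_6\le Cd$ and $\|\Psi_{W'}\|_\infty\le C$, hence the first bound. The second follows from (3.4), since $\|W'-W\|_6\le Cd^{1/3}$. ∎

### 6.2. Regularity on exponentially large tori

Let $\Lambda=[-L/2,L/2)^3$. Regard $\xi|_\Lambda$ as white noise on $\mathbb T$, and let $V_L$ be its convolution with $w$ on $\mathbb T$. Then $V_L=V$ on $B_{L/2-1}$.

**Proposition 6.3.** *There are $\ell$ and $g_0$ such that, for $g\le g_0$ and $20R\le L\le e^{S/g^2}$,*
$$\mathbb P\big([\Psi_{\mathcal T(gV_L)}-\mathbf 1]>\kappa_0/2\big)\le e^{-7S/g^2}. \tag{6.4}$$

*Proof.* Put $W_\lambda=\lambda\mathcal T(gV_L)$. We show that, if $\mathcal R=\{W_\lambda\text{ is regular}\}$ has probability at least $\frac34$, then (6.4) holds for $\Psi=\Psi_{W_\lambda}$.

This suffices. Indeed, $\|W_{\lambda'}-W_\lambda\|_2\le CL^{3/2}|\lambda'-\lambda|$. By Lemma 6.2, the bound $[\Psi-\mathbf 1]\le\kappa_0/2$ makes $W_{\lambda'}$ regular whenever $|\lambda'-\lambda|\le cL^{-3/2}$. So we pass from $\lambda=0$ to $\lambda=1$ in finitely many steps.

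We choose a small $\kappa>0$, then $\ell$, and then $g_0$. By Lemma 5.1, shifting the noise by $k$ changes $W_\lambda$ by at most $Cg\|k\|_2$ in $L^2$.

*Step 1: typical fluctuations.* The law of $\Psi(x)$ does not depend on $x$. Let $X$ be the real or imaginary part of one of its entries, with median $m_X$. Let $M$ be the matrix formed from these medians.

Both $\mathcal R\cap\{X\le m_X\}$ and $\mathcal R\cap\{X\ge m_X\}$ have probability at least $\frac14$. Apply (3.2) to them with $r=g^{-1/2}$, and use the second bound of Lemma 6.2. This gives
$$\mathbb P\big(|\Psi(x)-M|>Cg^{1/6}\big)\to0\qquad(g\to0),$$
uniformly in $L$ and $\lambda$. On $\mathcal R$ we have $|\Psi|\le C$, so also $|M|\le C$. Hence
$$X_y=\Big(\frac1{|B_\ell|}\int_{B_\ell(y)}|\Psi-M|^6\Big)^{1/6}$$
satisfies $\mathbb E[1_{\mathcal R}X_y^6]\to0$. For small $g$, the event $\mathcal R\cap\{X_y\le\kappa\}$ therefore has probability at least $\frac12$.

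*Step 2: large deviations.* Apply (3.2) to this event with $r=c\kappa\ell^{1/2}/g$. The first bound of Lemma 6.2 gives
$$\mathbb P(X_y>2\kappa)\le e^{-c\kappa^2\ell/g^2}.$$
Take a union bound over the covering used in Lemma 6.1. The event $\mathcal A=\{[\Psi-M]\le C\kappa\}$ then satisfies
$$\mathbb P(\mathcal A^c)\le CL^3e^{-c\kappa^2\ell/g^2}\le e^{-7S/g^2}\le\kappa,$$
provided $c\kappa^2\ell\ge11S$ and $g$ is small.

*Step 3: identification of $M$.* Let $\bar\Psi=L^{-3}\int_{\mathbb T}\Psi$. Since $\|\eta G_W\|\le1$ and $G_W-G_W^*=2i\eta G_W^*G_W$,
$$|\bar\Psi|\le1,\qquad\tfrac12(\bar\Psi+\bar\Psi^*)=L^{-3}\int_{\mathbb T}\Psi^*\Psi. \tag{6.5}$$
Conjugation by the reflection $x\mapsto-x$ turns $G_{\check W}$ into $-G_W^*$. So replacing $W$ by $\check W$ replaces $\bar\Psi$ by $\bar\Psi^*$. Since $\check W_\lambda$ and $W_\lambda$ have the same law, the matrix $m=\mathbb E\bar\Psi$ is Hermitian.

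Step 2 gives $|m-M|\le C\kappa$. Thus $[\Psi-m]\le C\kappa$ on $\mathcal A$. Take one realization in $\mathcal A\cap\mathcal R$. Then (6.5) gives $|m-m^2|\le C\kappa$, while regularity gives $|m-\mathbf 1|\le\kappa_0+C\kappa\le\frac12$. Hence $|m-\mathbf 1|\le C\kappa$.

So $[\Psi-\mathbf 1]\le C\kappa$ on $\mathcal A$. Choosing $\kappa$ with $C\kappa\le\kappa_0/2$ finishes the proof. ∎

## 7. Proof of the upper bounds

From now on $\ell$ is fixed by Proposition 6.3, constants may depend on it, and $g$ is small. Put
$$q=e^{-a^2/2g^2}=e^{-(S-\varepsilon/2)/g^2}.$$
We write $X\lesssim Y$ for $X\le e^{C/g}Y$. By (5.1) and (3.2),
$$\mathbb P\Big(g\sup_{|y-z|\le R+1}\mathcal N_y(V)>a\Big)\le e^{-(a/g-C)^2/2}\lesssim q. \tag{7.1}$$
Fix cutoffs $\chi_1\in C_c^\infty(B_{L/8})$ and $\chi_2\in C_c^\infty(B_{L/4})$, with values in $[0,1]$ and gradients at most $C/L$. We take them equal to $1$ on $B_{L/16}$ and $B_{L/8}$ respectively. Functions supported in $B_{L/4}$ are identified with functions on $\mathbb T$.

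### 7.1. The main estimate

**Proposition 7.1.** *For $20R\le L\le q^{-2/3}$ and Borel sets $I\subset[-1/L,1/L]$,*
$$N(I)\le CL^{-3}\min\{1,\,g^{-2}L^{3/2}|I|\}+e^{C/g}q\,|I| .$$

*Proof.* Write $P=P_I(H)$. By (2.1), $L^3N(I)\le C\,\mathbb E\|\chi_1P\|_{\rm HS}^2$.

*Step 1: splitting the noise.* Realize $\xi$ as $\sqrt{1-2g^2}\,\xi_0+g\xi_1+g\xi_2$, with independent white noises, and put $V_j=w*\xi_j$. The rare sites are defined through $\xi_0$ alone:
$$Z=\Big\{z\in\mathbb Z^3:\ |z|\le\tfrac L4+1,\ \ g\sup_{|y-z|\le R+1}\mathcal N_y(V_0)>a\Big\},\qquad\mathcal Y_\varrho=\bigcup_{z\in Z}B_\varrho(z).$$
Let $f_1=1_\Lambda$ and $f_2=1_{\mathcal Y_2}$. For $j=1,2$ put
$$u_j=w*f_j,\qquad t_j=\frac{\xi_j(f_j)}{\|f_j\|_2},\qquad s_j=\frac{g^2t_j}{\|f_j\|_2},\qquad\xi'=\xi-g^{-1}(s_1f_1+s_2f_2).$$
If $Z=\emptyset$, all terms involving $f_2$ are omitted.

Given $\xi_0$, the variables $t_1,t_2$ are standard normal and independent of each other and of $\xi'$. With $V'=w*\xi'$,
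$$gV=gV'+s_1u_1+s_2u_2 .$$
Here $0\le u_j\le1$, $u_1=1$ on $B_{L/4}$, $u_2=1$ on $\mathcal Y_1$, and $u_2=0$ outside $\mathcal Y_3$.

*Step 2: the good event.* Put $\widetilde W=\mathcal T(gV'_L)$ and $Y'=1_{B_{L/4}}(gV'-\widetilde W)$. Let $\mathcal G$ be the event, determined by $(\xi_0,\xi')$, that

- (G1) $\widetilde W$ is regular;
- (G2) $|Y'|\le g^{-1}1_{\mathcal Y_1}$;
- (G3) every cube of side $q^{-1/3}$ contains at most $e^{C_1/g}$ points of $Z$.

We claim that $\mathbb P(\mathcal G^c)\le2e^{-7S/g^2}$ if $C_1$ is large.

Outside an event of probability $CL^3e^{-c/g^3}$, all $|t_j|$ and $\sup_\Lambda|V_j|$ are at most $g^{-3/2}$. In that case $\|\widetilde W-\mathcal T(gV_L)\|_2\le Cg^{1/2}$ by Lemma 5.1. So (G1) follows from Lemma 6.2, outside the event in (6.4).

In the same case, $|gV'-\sqrt{1-2g^2}\,gV_0|\le Cg^{1/2}$ on $\Lambda$. Let $x\in B_{L/4}\setminus\mathcal Y_1$. The lattice point nearest to $x$ is not in $Z$. By (5.1),
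$$\mathcal N_y(gV'_L)\le a+CR^2g^{1/2}\le a_1\qquad\text{for all }y\in B_R(x).$$
Thus $Y'(x)=0$. Since also $|Y'|\le Cg^{-1/2}$, (G2) holds.

For (G3), note that the events $\{z\in Z\}$ are independent along each coset of $7R\,\mathbb Z^3$. By (7.1), the number of rare sites in one cube and one coset has mean at most $e^{C/g}$. By Chernoff's bound, it exceeds $3e^{C/g}$ with probability at most $\exp(-e^{C/g})$. A union bound proves the claim.

*Step 3: representing $P$ through the comparison operator.* Work on $\mathcal G\cap\{|t_1|,|t_2|\le g^{-3/2}\}$. Write $G=G_{\widetilde W}$ and $\Psi=\Psi_{\widetilde W}$. On $B_{L/4}$,
$$gV=\widetilde W+s_1+Y,\qquad Y=Y'+s_2u_2=(Y'+s_2u_2^{1/2})\,u_2^{1/2}.$$
The operator $\Theta=L(H-s_1+i\eta)P$ has norm at most $3$. Put $b_j^0=\chi_j$ and $b_j^1=-iL\,\boldsymbol\sigma\cdot\nabla\chi_j$. Computing $(H_0+\widetilde W+i\eta)\chi_jP$, we find
$$\chi_jP=\eta G^*\big(b_j^0P\Theta+b_j^1P\big)-G^*Y\chi_jP .$$
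Insert the identity for $j=2$ into the one for $j=1$, and use $\|\eta G^*\|\le1$. This gives
$$\|\chi_1P\|_{\rm HS}\le C\sum_{m,n}\|K_{mn}u_1^{1/2}P\|_{\rm HS}+C\sum_j\|G^*Y\chi_jP\|_{\rm HS}, \tag{7.2}$$
where $K_{mn}=\eta G^*b_1^m\,\eta G^*b_2^n$. The norm $\|\eta G_0\|_{\mathfrak S_4}$ is finite and independent of $L$. So (6.2) gives $\|K_{mn}\|_{\rm HS}\le C$.

By (6.2), the last terms in (7.2) are bounded by constant multiples of $\|G_0^*\Phi^*Y\chi_jP\|_{\rm HS}$, with $\Phi\in\{\mathbf 1,\Psi\}$. We split them using the projection $\Pi$ onto momenta $|k|<q^{1/2}$.

For the high momenta, divide $\Lambda$ into equal cubes of side comparable to $\min\{L,q^{-1/3}\}$. By (G3), each cube meets $\mathcal Y_3$ in a set of volume $\lesssim1$. On each cube, write $\phi=(\phi-\bar\phi)+\bar\phi$ and use Hölder's inequality and (3.5). This yields
$$\|1_{\mathcal Y_3}\phi\|_2^2\lesssim\|\nabla\phi\|_2^2+(q+\eta^2)\|\phi\|_2^2 .$$
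Hence $\|(1-\Pi)G_0^*1_{\mathcal Y_3}\|\lesssim1$.

For the low momenta, let $K'$ range over the operators $\Pi G_0^*\Phi^*\chi_jY'$ and $\Pi G_0^*\Phi^*\chi_ju_2^{1/2}$. Then
$$\|K'\|_{\rm HS}^2\lesssim\frac{|Z|}{L^3}\sum_{k\in\frac{2\pi}L\mathbb Z^3,\ |k|<q^{1/2}}\frac1{k^2+\eta^2}\le C|Z|\,(q^{1/2}+L^{-1}).$$
Altogether,
$$\|\chi_1P\|_{\rm HS}^2\le C\sum_{m,n}\|K_{mn}u_1^{1/2}P\|_{\rm HS}^2+e^{C/g}\Big(\sum_{K'}\|K'u_2^{1/2}P\|_{\rm HS}^2+\|1_{\mathcal Y_3}P\|_{\rm HS}^2\Big). \tag{7.3}$$
The operators $K_{mn}$ and $K'$ depend only on $(\xi_0,\xi')$.

*Step 4: averaging.* We take the expectation of the three terms in (7.3) on $\mathcal G$.

The density of $s_1$ is at most $g^{-2}L^{3/2}$. By Lemma 4.1(i) and the trivial bound, the first term contributes at most $C\min\{1,g^{-2}L^{3/2}|I|\}$.

Given $\xi_0$, the density of $s_2$ is $\lesssim|Z|^{1/2}$. By (G3), $|Z|\lesssim1+qL^3$. Lemma 4.1(i) therefore bounds the $t_2$-average of the second term by
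$$e^{C/g}\,|Z|\,(1+qL^3)^{1/2}(q^{1/2}+L^{-1})\,|I|\lesssim|Z|\,|I| .$$
The last inequality uses $L\le q^{-2/3}$. By (7.1), $\mathbb E|Z|\lesssim qL^3$.

For the third term, drop the restriction to $\mathcal G$ and fix $z$. Split off the component of $\xi_1$ along $1_{B_7(z)}$. Then $gV=W+su$, where $u=1$ on $B_6(z)$ and $s$ is a Gaussian of standard deviation $cg^2$, independent of $(W,\xi_0)$. By Lemma 4.2,
$$\mathbb E\big[1_{z\in Z}\|1_{B_3(z)}P\|_{\rm HS}^2\big]\le Cg^{-2}|I|\ \mathbb E\Big[1_{z\in Z}\big(1+\sup_{B_6(z)}|W|\big)^4\Big]\lesssim q\,|I| .$$
Here we used (7.1) and the fact that $\sup_{B_6(z)}|W|>1/g$ has probability at most $Ce^{-c/g^4}$. Summing over $z$ gives $\lesssim qL^3|I|$.

It remains to treat the complement of the event in Step 3. The event $\mathcal B=\mathcal G^c\cup\{|t_2|>g^{-3/2}\}$ is independent of $t_1$, and $\mathbb P(\mathcal B)\le q^6$. Apply Lemma 4.2 in $s_1$, with $\varrho=L/8$ and $W=gV-s_1u_1$. We have $\mathbb E(1+\sup_{B_{L/4}}|W|)^8\le CL^3$, so the Cauchy–Schwarz inequality gives
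$$\mathbb E\big[1_{\mathcal B}\|\chi_1P\|_{\rm HS}^2\big]\le Cg^{-2}L^{9/2}\cdot L^{3/2}q^3\,|I|\lesssim qL^3|I| .$$
On $\{|t_1|>g^{-3/2}\}$ the same argument applies, with a factor $e^{-c/g^3}$ from the density of $t_1$ in place of $q^3$. Adding all contributions proves the proposition. ∎

### 7.2. Proof of Theorem 2.1(ii)–(iv)

Take $L=q^{-2/3}$ in Proposition 7.1. Then $\rho_g(E)\lesssim q$ for a.e. $|E|\le q^{2/3}$. This proves (ii), and also (iii) for $r\le q^{2/3}$. For $q^{2/3}\le r\le r_0\le1/(20R)$, part (iii) follows by taking $L=1/r$.

For (iv), let $L=C_2/r$ with $C_2\ge1$. Put $\widetilde W=\mathcal T(gV_L)$ and $\phi=\chi_1\Psi_{\widetilde W}\,v$, where $v\in\mathbb C^2$ is a unit vector. If $\widetilde W$ is regular, then $\kappa_0\le10^{-2}$ and (6.1) give
$$\|\phi\|_2\ge cL^{3/2},\qquad\|\phi\|_\infty\le C,\qquad\|(H_0+\widetilde W)\phi\|_2\le CL^{1/2}.$$
By (7.1) and the Gaussian tail of $V$, we have $\mathbb E\|\chi_1(gV-\widetilde W)\|_2^2\lesssim qL^3$. In the range of (iv), $qL^2\le C_2^2e^{-\varepsilon/2g^2}$.

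So, with probability at least $\frac12$,
$$\|H\phi\|\le CL^{-1}\|\phi\|,$$
where $C$ does not depend on $C_2$. Choose $C_2\ge2C$. Then $\|P_{[-r,r]}(H)\phi\|^2\ge\frac34\|\phi\|^2$, and hence $\|1_{B_{L/8}}P_{[-r,r]}(H)\|_{\rm HS}^2\ge\frac34$. Now (2.1) gives (iv). ∎

## Appendix A. Zero modes

**Lemma A.1.** $0<S<\infty$.

*Proof.* Let $U=w*h$, and let $\psi\ne0$ lie in $\ker(H_0+U)$. Then
$$\|\nabla\psi\|_2=\|U\psi\|_2\le\|U\|_3\|\psi\|_6\le C\|h\|_2\|\nabla\psi\|_2 ,$$
so $S>0$.

Now take $0\ne h\in C_c^\infty$ with $h\ge0$. The operator $U^{1/2}H_0^{-1}U^{1/2}$ is compact, self-adjoint and nonzero. It has an eigenvector $f$ with eigenvalue $\mu\ne0$. The function $H_0^{-1}U^{1/2}f$ lies in $L^2$ and is a zero mode of $H_0-\mu^{-1}U$. So $S<\infty$. ∎

**Lemma A.2.** *If $a_2<\sqrt{2S}$, there is $C$ such that $\|\nabla\phi\|_2\le C\|(H_0+w*h)\phi\|_2$ for all $\phi\in H^1(\mathbb R^3,\mathbb C^2)$ and all real $h$ with $\|h\|_2\le a_2$.*

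*Proof.* Otherwise there are $U_n=w*h_n$ and $\phi_n$ with $\|h_n\|_2\le a_2$, $\|\nabla\phi_n\|_2=1$ and $(H_0+U_n)\phi_n\to0$. Then $\|U_n\phi_n\|_2\to1$. Summing over unit cubes $Q$, we have $\sum_Q\|U_n\|^2_{L^\infty(Q)}\le C$. Therefore $\sup_Q\|\phi_n\|_{L^2(Q)}\ge c$.

After translating and passing to a subsequence, $h_n\rightharpoonup h$ in $L^2$ and $\phi_n\to\phi\neq0$ in $L^2_{\rm loc}$. The limit satisfies $\phi\in L^6$, $\nabla\phi\in L^2$ and $H_0\phi=-U\phi$, where $U=w*h\in L^2$.

Since $U\phi\in L^{3/2}$, Liouville's theorem gives $\phi=-H_0^{-1}U\phi\in L^3$. Then $U\phi\in L^{6/5}$, so $\phi\in L^2$. Thus $\phi$ is a zero mode, although $\frac12\|h\|_2^2<S$. This is a contradiction. ∎
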